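\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Conj}[subsection]{Conjecture}
\numberwithin{equation}{section}

\newcommand\bA{{\mathbf A}}\newcommand\bB{{\mathbf B}}\newcommand\bC{{\mathbf C}}
\newcommand\bG{{\mathbf G}}\newcommand\bO{{\mathbf O}}\newcommand\bT{{\mathbf T}}
\newcommand\bU{{\mathbf U}}\newcommand\bX{{\mathbf X}}\newcommand\bY{{\mathbf Y}}
\newcommand\ba{{\mathbf a}}
\newcommand\CC{\mathbb C}\newcommand\QQ{\mathbb Q}\newcommand\ZZ{\mathbb Z}
\newcommand\FF{\mathbb F}\newcommand\GG{\mathbb G}\newcommand\Aone{\mathbb A^1}
\newcommand\cE{{\mathcal E}}\newcommand\cF{{\mathcal F}}\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}\newcommand\cJ{{\mathcal J}}\newcommand\cK{{\mathcal K}}
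\newcommand\cL{{\mathcal L}}\newcommand\cN{{\mathcal N}}\newcommand\cP{{\mathcal P}}
\newcommand\cR{{\mathcal R}}\newcommand\cS{{\mathcal S}}
\newcommand\fa{{\mathfrak a}}\newcommand\fb{{\mathfrak b}}\newcommand\fc{{\mathfrak c}}
\newcommand\fg{{\mathfrak g}}\newcommand\fm{{\mathfrak m}}
\newcommand\qlb{{\overline{\QQ}}_\ell}
\newcommand\kb{{\overline k}}
\newcommand\x{\times}\newcommand\ten{\otimes}
\newcommand\la{\langle}\newcommand\ra{\rangle}
\newcommand\hD{{\widehat D}}\newcommand\hZ{{\widehat Z}}
\newcommand\bPhi{\boldsymbol{\Phi}}
\newcommand\Av{\operatorname{Av}}\newcommand\Exp{\operatorname{Exp}}
\newcommand\Par{\operatorname{Par}}\newcommand\Fou{\operatorname{Four}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\gl{{\mathbf{GL}}}\newcommand\Spr{{\mathbf{Spr}}}

\begin{document}

\title{$\gamma$-sheaves on spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

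\begin{abstract}
Let $\bX$ be a smooth affine spherical variety with connected generic Borel stabilizers, reduced modulo a large prime. We decompose the space of functions on $\bX(\FF_q)$ into series indexed by the Frobenius-stable semisimple classes of the dual group of $\bX$. This is a finite field form of a conjecture of Sakellaridis and Venkatesh.

To a good representation $\rho$ of this dual group we attach an irreducible perverse sheaf on $\bX\x\bX$, and we prove that its trace of Frobenius acts on each series by a product of Gauss sums. These sheaves are multiplicative in $\rho$ and commute with the horospherical transform. When $\bX$ is a group one recovers the non-linear Fourier transforms of Braverman and Kazhdan.

Both results are deduced from Knop's description of the invariant differential operators on $\bX$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Some notations}
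Let $F=\FF_q$ have characteristic $p\ne\ell$. We fix $q^{1/2}\in\qlb$ and a non-trivial character $\psi:F\to\qlb^\x$. Varieties are printed in boldface, $Y$ stands for $\bY(F)$, and $\cS(Y)$ is the space of $\qlb$-valued functions on $Y$. The trace of Frobenius of a Weil complex $\cF$ is written $\chi(\cF)$.

A {\it kernel} is a constructible complex on a product of two varieties. Kernels are composed by the rule
$$
\cF\circ\cG=(p_{13})_!(p_{12}^*\cF\ten p_{23}^*\cG),
$$
so that $\chi$ turns composition into multiplication of matrices. We call a kernel $\cF$ on $\bY\x\bY$ {\it perverse} if $\cF[\dim\bY]$ is a perverse sheaf.

A {\it Kummer sheaf} on a torus is a rank one local system which is trivialized by a separable isogeny. A character $\theta$ of the group of $F$-points defines a Kummer sheaf $\cL_\theta$ with $\chi(\cL_\theta)=\theta$.

\subsection{$\gamma$-functions for $\gl(n)$}
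The Deligne--Lusztig series \cite{DL} of $\gl(n,F)$ are indexed by Frobenius-stable unordered collections $\cL_1,\dots,\cL_n$ of Kummer sheaves on $\GG_m$. Such a collection breaks into Frobenius orbits, and an orbit of length $d_j$ comes from a character $\theta_j$ of $\FF_{q^{d_j}}^\x$. Put
\begin{equation}\label{E:gamma}
\gamma_\psi(\cL_1,\dots,\cL_n)=q^{-n/2}\prod_j\Big(-\sum_{t\in\FF_{q^{d_j}}^\x}\psi(\operatorname{Tr}t)\,\theta_j(t)\Big).
\end{equation}
By \cite{Ko}, the element $(-1)^nq^{-n^2/2}\sum_g\psi(\operatorname{tr}g)g$ acts by this scalar on the whole series.

Braverman and Kazhdan \cite{BK1,BK2} pulled \eqref{E:gamma} back to an arbitrary reductive group along a representation $\rho$ of the dual group. They conjectured that the resulting central function comes from an irreducible perverse sheaf. Sakellaridis \cite{Sa} proposed that their program belongs to affine spherical varieties, a group being the simplest case. We carry this out over finite fields. The first difficulty is that the series on which the $\gamma$-function should be defined have to be constructed.

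\subsection{The case of a spherical variety}\label{SS:setup}
Let $k\subset\CC$ be a number field and let $\bG$ be a split connected reductive group over $k$, with Borel subgroup $\bB=\bT\bU$ and Weyl group $W$. Let $\varrho$ be the half-sum of the positive roots. Let $\bX$ be a smooth affine spherical $\bG$-variety whose open $\bB$-orbit $\bX^\circ$ has a $k$-point $x_0$. This point identifies $\bX^\circ/\bU$ with a quotient torus $\bA$ of $\bT$. We write $\ba:\bX^\circ\to\bA$ for the projection and $\Lambda$ for the character lattice of $\bA$.

The little Weyl group $W_X\subset W$ acts on $\Lambda$ (cf. \cite{Kn1}). Throughout the paper we assume that
\begin{equation}\label{E:assume}
\varrho-w\varrho\in\Lambda\qquad\text{for all }w\in W_X.
\end{equation}
These weights always lie in $\Lambda\ten\QQ$, so \eqref{E:assume} holds if the stabilizer of $x_0$ in $\bB$ is connected. The dual group $\bG_X^\vee$ of \cite{SV,KnS} has maximal torus $\bA^\vee$ and Weyl group $W_X$. Only these two objects will be used.

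We fix models of $\bG$, $\bX$ and $\ba$ over a ring of $S$-integers of $k$. A statement holds {\it for almost all $F$} if it holds for all finite extensions $F$ of the residue fields at all but finitely many places.

Let $\Par_F$ be the set of Frobenius-stable $W_X$-orbits of Kummer sheaves on $\bA_{\overline F}$. In other words, these are the semisimple classes of $\bG_X^\vee$ which are stable under $q$-th powers. Pull-back to $\bT$ sends $s\in\Par_F$ to a Frobenius-stable $W$-orbit $\iota(s)$, that is, to a geometric conjugacy class in the sense of \cite{DL}.

\begin{Thm}\label{T:series}
For almost all $F$ there is a natural $G$-stable decomposition
$$
\cS(X)=\bigoplus_{s\in\Par_F}\cS(X)_s
$$
with the following properties.
\begin{enumerate}
\item All irreducible constituents of $\cS(X)_s$ belong to the Deligne--Lusztig series of $\iota(s)^{-1}$.
\item For a character $\theta$ of $A$ the function $\theta\circ\ba$, extended by zero, lies in $\cS(X)_s$, where $s$ is the orbit of $\cL_\theta$.
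\end{enumerate}
In particular, the parameter of any irreducible representation which occurs in $\cS(X)$ comes from a Frobenius-stable class in $\bG_X^\vee$.
\end{Thm}

\noindent
{\bf Example.} For $\bX=\mathbf{SO}(2n+1)/\gl(n)$ one has $\bA=\bT$, while $\bG_X^\vee$ is the subgroup $\mathbf{Sp}(2\lceil n/2\rceil)\x\mathbf{Sp}(2\lfloor n/2\rfloor)$ of $\mathbf{Sp}(2n)$ (cf. \cite{KnS}). Thus for $n\ge2$ the map $\iota$ is neither injective nor surjective. The theorem excludes many series of $G$ from $\cS(X)$, and it splits others into pieces which the center of the group algebra does not separate.

\subsection{$\gamma$-sheaves}
A representation $\rho$ of $\bG_X^\vee$ will enter only through its weights. So let $\rho$ be any $W_X$-stable collection $\lambda_1,\dots,\lambda_n$ of cocharacters of $\bA$, $n\ge1$. Following \cite{BK2}, we call $\rho$ {\it good} if there is $\sigma\in\Lambda$ such that $\sigma\circ\ba$ extends to an invertible function on $\bX$ and $\la\lambda_i,\sigma\ra>0$ for all $i$. One can always achieve this by adding a factor $\GG_m$ to $\bG$ and $\bX$. For $s\in\Par_F$ and $\cL\in s$ set
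$$
\gamma_{\rho,\psi}(s)=\gamma_\psi(\lambda_1^*\cL,\dots,\lambda_n^*\cL).
$$

Let $p_\rho(t)=\lambda_1(t_1)\cdots\lambda_n(t_n)$. Denote by $\bPhi_{\bA,\rho,\psi}$ the $!$-direct image of $\cL_\psi(\sum t_i)[n](\frac n2)$ under the map $\GG_m^n\x\bA\to\bA\x\bA$, $(t,x)\mapsto(x,p_\rho(t)x)$. Let $\cH$ be the kernel of the horospherical transform, i.e. the constant sheaf on the graph of $\ba$, extended by zero to $\bX\x\bA$. Here is the main result.

\begin{Thm}\label{T:main}
Let $\rho$ be good. After replacing $k$ by a finite extension, for almost all $F$ there is a $\bG$-equivariant Weil kernel $\bPhi_{\bX,\rho,\psi}$ on $\bX\x\bX$ such that:
\begin{enumerate}
\item $\bPhi_{\bX,\rho,\psi}$ is perverse and geometrically irreducible;
\item $\chi(\bPhi_{\bX,\rho,\psi})$ acts on $\cS(X)_s$ by $\gamma_{\rho,\psi}(s)$, for every $s\in\Par_F$;
\item $\bPhi_{\bX,\rho,\psi}\circ\cH\simeq\cH\circ\bPhi_{\bA,\rho,\psi}$.
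\end{enumerate}
If $\rho_1$ and $\rho_2$ are good for one and the same $\sigma$, then for almost all $F$ there is an isomorphism over $\overline F$
\begin{equation}\label{E:mult}
\bPhi_{\bX,\rho_1,\psi}\circ\bPhi_{\bX,\rho_2,\psi}\simeq\bPhi_{\bX,\rho_1\oplus\rho_2,\psi}.
\end{equation}
\end{Thm}

By (3), the left hand side of that isomorphism vanishes outside of $\bX^\circ\x\bA$. This is the analogue for $\bX$ of the vanishing conjecture of \cite{BK2}. We also prove the analogue of their exactness conjecture for $D$-modules (Theorem \ref{T:K}).

\subsection{Relation to earlier work}
If $\bX$ is a reductive group with the two-sided action, then Theorem \ref{T:series} follows from \cite{DL}, and Theorem \ref{T:main} is a form of the conjectures of \cite{BK2}. These were established by Cheng and Ng\^o \cite{CN} for $\gl(n)$, and in general by Chen \cite{Ch}, Laumon and Letellier \cite{LL}, and Bezrukavnikov and Deshpande \cite{BD}. Periods of Deligne--Lusztig characters on symmetric and spherical varieties are studied in \cite{Lu2,Shi}; see also \cite{TP}. Fourier transforms on some singular cones over $F$ are constructed in \cite{Sl}.

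Our method owes a great deal to the group case. Ben-Zvi and Gunningham \cite{BZG} and Gannon and Ginzburg \cite{GG} build central $D$-modules on $\bG$ out of modules over the center of the enveloping algebra. We replace this center by Knop's algebra of invariant differential operators; the classical counterpart of this is the group scheme action of \cite{Kn2}. The idea of reaching characteristic $p$ by lifting character sheaves is Chen's \cite{Ch}.

\subsection{What is not proved}
Nothing is claimed here about local fields or about small characteristics, and the places excluded in Theorem \ref{T:main} depend on $\rho$. We also leave open the following.

\begin{Conj}
For almost all $F$ every space $\cS(X)_s$ is non-zero, Theorem \ref{T:main} holds for all good $\rho$ simultaneously, and composition with $\bPhi_{\bX,\rho,\psi}$ is $t$-exact.
\end{Conj}

\section{Invariant differential operators}

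In this section the ground field is $\CC$.

\subsection{Knop's theorem}
Let $D$ be the ring of differential operators on $\bX$. It is a simple domain. Put $Z=D^\bG$ and $\fa^*=\Lambda\ten\CC$, and let $W_X$ act on $\fa^*$ by $w\cdot\xi=w(\xi-\varrho)+\varrho$. For $\mu\in\Lambda$ put $f^\mu=\mu\circ\ba$. Then $\CC[\bX]=\bigoplus V_\mu$, where $\mu$ runs over a monoid which generates $\Lambda$, and $V_\mu$ is the simple $\bG$-module containing $f^\mu$.

\begin{Thm}[Knop \cite{Kn1}]
Every $z\in Z$ acts on $V_\mu$ by a scalar $z(\mu)$, and this identifies $Z$ with the ring of polynomials on $\fa^*$ invariant under the above action of $W_X$.
\end{Thm}

The point $\xi$ induces the infinitesimal character $\varrho-\xi$ on the center $Z(\fg)$ of the enveloping algebra. Hence $Z$ is finite over $Z(\fg)$. By Zariski density, $zf^\xi=z(\xi)f^\xi$ for all complex powers $f^\xi$.

Put $\fc=\operatorname{Spec}Z$. A {\it label} is an orbit of $\Lambda\rtimes W_X$ in $\fa^*$; we regard it as a discrete subset of $\fc$. By \eqref{E:assume} the labels are the points of $\bA^\vee/W_X$, where $\bA^\vee=\fa^*/\Lambda$ carries the usual action.

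\subsection{Bounded bimodules}
Let $\Sigma\subset\Lambda$ be a finite set stable under $W_X$ and under $-1$. Denote by $\Gamma_\Sigma\subset\fc\x\fc$ the reduced image of $\{(\xi+\epsilon,\xi):\xi\in\fa^*,\ \epsilon\in\Sigma\}$. An element of a $Z$-bimodule is {\it bounded by} $\Sigma$ if the ideal of $\Gamma_\Sigma$ in $Z\ten Z$ kills it. A bimodule is {\it bounded} if each element is bounded by some $\Sigma$.

\begin{Lem}
The bimodule $D$ is bounded.
\end{Lem}
\begin{proof}
An element $d\in D$ generates a finite-dimensional $\bG$-module. Hence $dV_\mu\subset\bigoplus_{\epsilon\in\Sigma}V_{\mu+\epsilon}$ for some $\Sigma$ independent of $\mu$. An element $R\in Z\ten Z$ multiplies the component $V_\mu\to V_{\mu+\epsilon}$ of $d$ by $R(\mu+\epsilon,\mu)$. So $R\cdot d=0$ if $R$ vanishes on $\Gamma_\Sigma$.
\end{proof}

\subsection{Completion}\label{SS:completion}
Let $\hZ=\prod_{x\in\fc}\hZ_x$ be the product of the completed local rings at closed points. It is flat over $Z$ and contains the holomorphic functions on $\fc$. Both projections $\Gamma_\Sigma\to\fc$ are finite. Hence for a finitely generated bounded bimodule $M$ both $\hZ\ten_ZM$ and $M\ten_Z\hZ$ are the product of the completions of $M$ at the points of $\fc\x\fc$. Passing to the limit, we get
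$$
\widehat M:=\hZ\ten_ZM=M\ten_Z\hZ
$$
for every bounded $M$. This identification is compatible with tensor products over $Z$, since $\Gamma_\Sigma\x_\fc\Gamma_{\Sigma'}$ is finite over each of the three copies of $\fc$. Thus $\hD$ is a ring containing $D$ and $\hZ$.

Let $m\in M$ be bounded by $\Sigma$. Suppose that $R\in Z\ten Z$ and holomorphic functions $h,h'$ on $\fc$ satisfy $h(x)=R(x,y)h'(y)$ on $\Gamma_\Sigma$. Since $\Gamma_\Sigma$ is also reduced as an analytic space,
\begin{equation}\label{E:commute}
hm=(R\cdot m)h'\quad\text{in }\widehat M.
\end{equation}
In particular, the regular functions on $\bA^\vee/W_X$ are central in $\hD$. So is the characteristic function $1_s\in\hZ$ of a label $s$.

A complex $N$ of $D$-modules or bimodules is {\it $Z$-finite} if the left action of $Z$ on its cohomology is locally finite. Then $N\to\hD\ten_DN$ is a quasi-isomorphism, so the center of $\hD$ acts on $N$ functorially in the derived category. We put $N_s=1_sN$, and say that $N$ {\it has label $s$} if $N=N_s$. If the total cohomology of $N$ has finite length then $N=\bigoplus_sN_s$.

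\subsection{Borel orbits}\label{SS:orbits}
Let $j:\bO\to\bX$ be one of the finitely many $\bB$-orbits. After a choice of base point $\bA_\bO=\bO/\bU$ is a torus. We use the notations $\ba_\bO$, $\Lambda_\bO$, $\fa_\bO^*$ and $D_\bO=D(\bA_\bO)\supset\CC[\fa_\bO^*]$. Since $\bO$ is affine, the functor $j_+\ba_\bO^*$ is exact. It is given by a $(D,D_\bO)$-bimodule $N_\bO$, which is therefore torsion-free over $\CC[\fa_\bO^*]$. We say that $\bO$ has {\it maximal rank} if $\dim\bA_\bO=\dim\bA$.

\begin{Lem}\label{L:orbit}
There is an injective affine map $\phi:\fa_\bO^*\to\fa^*$, defined over $\QQ$, such that $N_\bO$ is bounded when $Z$ acts on the right through $\phi$. For $\bO=\bX^\circ$ one can take $\phi=\mathrm{id}$. If $\bO$ has maximal rank, the linear part of $\phi$ maps $\Lambda_\bO$ to $\Lambda$. Otherwise $N_\bO$ is a torsion left $Z$-module.
\end{Lem}
\begin{proof}
Let $\xi$ be the generic point of $\fa_\bO^*$ and let $N=j_+(\mathcal O_\bO f^\xi)$ be the fiber of $N_\bO$ at $\xi$. The ideal of $\overline\bO\setminus\bO$ in the affine variety $\overline\bO$ contains a $\bB$-eigenfunction, which has no zeros on $\bO$. By Bernstein's lemma on $b$-functions, $N$ is a simple module over $D\ten\CC(\xi)$.

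The module $N$ contains a $\fb$-eigenvector $v$ of weight $\mu-\xi$, with $\mu$ a character of $\bT$. The algebra $Z$ commutes with $\fb$ and is finite over $Z(\fg)$. So we may take $v$ to be a $Z$-eigenvector, and its eigenvalue has the form $\phi(\xi)=\varrho-w(\varrho+\mu-\xi)$ with $w\in W$. For the open orbit take $v=f^\xi$. If $d$ is bounded by $\Sigma$ then so is $dv$. Since $v$ generates $N\supset N_\bO$, the bimodule $N_\bO$ is bounded.

Thus $Z$ acts on $N$ with eigenvalues in $\phi(\xi)+\Lambda$, which gives the last assertion. Right multiplication by $f^{\mu'}$, $\mu'\in\Lambda_\bO$, shows that $\phi(\xi+\mu')$ is an eigenvalue as well. Hence $\phi(\xi+\mu')\in w'\cdot\phi(\xi)+\Lambda$ for some $w'\in W_X$. If $\phi$ is surjective, this forces $w'=1$.
\end{proof}

\section{Character sheaves and series}\label{S:series}

\subsection{Conventions}
Fix $\kb\subset\CC$ and $\qlb\simeq\CC$. We view $D$-bimodules as $D$-modules on $\bX\x\bX$. An $\ell$-adic complex over $\kb$ and the regular holonomic complex of which it is the complex of solutions will be denoted by the same letter. This identification is fully faithful (cf. \cite[\S6.1]{BBD}). We normalize it so that perverse kernels correspond to bimodules and $\circ$ corresponds to $\ten^L_D$. Up to shift it takes $f_!$ to $f_+$, and it takes the Kummer sheaves on $\bA$ to the modules $\CC[\bA]f^\xi$ with rational $\xi$. So rational labels are $W_X$-orbits of Kummer sheaves.

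A {\it constituent} of a complex is a simple subquotient of its perverse cohomology. A complex is {\it glued} from some objects if it is an iterated extension of their shifts.

\subsection{Character sheaves}
A {\it standard} kernel on $\bX\x\bX$ is a Kummer sheaf on some $\bA_\bO\x\bA_{\bO'}$, pulled back to $\bO\x\bO'$ and extended by zero. For a Kummer sheaf $\cL$ on $\bA$ let $\cN_\cL$ be the standard kernel $\ba^*\cL\boxtimes\qlb$ on $\bX^\circ\x\bX^\circ$. Its first factor is the module $\CC[\bX^\circ]f^\xi$, which is generated by the $Z$-eigenvectors $f^{\xi+\mu}$, $\mu\in\Lambda$. So the label of $\cN_\cL$ is the orbit of $\cL$.

For a smooth affine subvariety $\bC\subset\bG_\kb$ let $\Av_\bC(\cF)$ be the $!$-direct image of $\qlb\boxtimes\cF$ under the diagonal action $\bC\x\bX\x\bX\to\bX\x\bX$. The constituents of the complexes $\Av_\bC(\cF)$ with $\cF$ standard will be called {\it character sheaves}. A kernel is {\it admissible} if its constituents are character sheaves. These notions are stable under $\Gal(\kb/k)$.

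A standard kernel is locally finite under $\fb$, hence it is $Z$-finite, with rational labels. Since $Z$ commutes with $\bG$, the functor $\Av_\bC$ preserves $Z$-finiteness and labels, and it also preserves the property of being $Z$-torsion. Thus admissible kernels are $Z$-finite.

For a complex $\cK$ on $\bG$ let $E(\cK)$ be the $!$-direct image of $\cK\boxtimes\qlb$ under $\bG\x\bX\to\bX\x\bX$, $(g,y)\mapsto(gy,y)$. Then $E(\cK)\circ N$ is the convolution of $N$ with $\cK$, and this operation preserves $Z$-finiteness and labels too. We use two examples from \cite[\S\S2--3]{BK2}.

The first is the Springer sheaf $\Spr$, which has the skyscraper at the unit as a direct summand \cite{BM}. The Bruhat decomposition shows that $E(\Spr)$ is glued from kernels $\Av_\bC E(\qlb|_\bU)$.

The second is $\cK_\cL=\operatorname{Ind}_\bT^\bG\cL$ for a Kummer sheaf $\cL$ on $\bT$. Put $E_\cL=E(\cK_\cL)$. It is glued from kernels $\Av_\bC E(\cL_\bB)$, where $\cL_\bB$ is the pull-back of $\cL$ to $\bB$. The kernel $E(\cL_\bB)$ is $\bB\x\bB$-equivariant against $\cL\boxtimes\cL^{-1}$. Hence $E_\cL$ is admissible, and by looking at infinitesimal characters we find that
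\begin{equation}\label{E:image}
(E_\cL)_s=0\quad\text{unless}\quad\cL\in\iota(s).
\end{equation}

The next lemma is proved by the argument of Mirkovi\'c and Vilonen \cite{MV}; compare also \cite{Gi}.

\begin{Lem}\label{L:adm}
Let $Q$ be a finitely generated $\bG$-equivariant $D$-bimodule on which both actions of $Z$ are locally finite with rational eigenvalues. Then $Q$ is an admissible perverse kernel.
\end{Lem}
\begin{proof}
$Q$ is a direct summand of $E(\Spr)\ten^L_DQ$. Since $Q$ is equivariant, this complex is glued from complexes $\Av_\bC(Q')$, where $Q'=E(\qlb|_\bU)\ten^L_DQ$. The cohomology of $Q'$ is $\bU\x\bU$-equivariant and locally finite under $Z(\fg\oplus\fg)$. So it is locally finite under $\fb\oplus\fb$, with rational eigenvalues. There are finitely many $\bB\x\bB$-orbits. Hence every finitely generated submodule of this cohomology is regular holonomic, and its constituents occur in standard kernels. It remains to note that $\Av_\bC$ commutes with filtered colimits and that $Q$ is finitely generated.
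\end{proof}

Labels were defined by means of differential operators. The following proposition makes them accessible to \'etale sheaves.

\begin{Prop}\label{P:link}
Let $P$ be a character sheaf with label $s$. There exist $\cL\in s$, a constituent $P'$ of $\cN_\cL$ and an indecomposable admissible perverse kernel $Q$ such that $P$ is a constituent of $Q\circ P$ and $P'$ is a constituent of $Q\circ P'$.
\end{Prop}
\begin{proof}
Choose $x\in s\subset\fc$ with $1_xP\ne0$, lift it to $\xi\in\fa^*$, and let $\cL$ be the corresponding Kummer sheaf. The vector $f^\xi$ shows that some constituent $P'$ of $\cN_\cL$ has $1_xP'\ne0$.

Let $\fm$ be the ideal of $s$ in $\CC[\bA^\vee]^{W_X}$. By Schur's lemma it kills $P$ and $P'$. Put
$$
Q=D1_xD\subset\hD/\fm\hD .
$$
The action maps $Q\ten_DP\to P$ and $Q\ten_DP'\to P'$ are non-zero, hence surjective.

For $y\in s$ the local ring $Z_y=\hZ_y/\fm\hZ_y$ is finite-dimensional, because the map $\fc\to\bA^\vee/W_X$ has discrete fibers. Since $D$ is bounded, $Q\subset\bigoplus_{y\in s}D\ten_ZZ_y$. Therefore $Q$ is locally finite under both actions of $Z$. It is $\bG$-equivariant since $1_x$ is $\bG$-invariant and commutes with $\fg$. By Lemma \ref{L:adm} it is admissible.

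Finally, $Q^\bG\subset\bigoplus Z_y$. An endomorphism of $Q$ is determined by the image of $1_x$, which must lie in $1_xQ^\bG=Z_x$. So every endomorphism is a scalar plus a nilpotent, and $Q$ is indecomposable.
\end{proof}

\begin{Cor}\label{C:galois}
Let $\tau\in\Gal(\kb/k)$. If an admissible kernel $N$ has label $s$, then $\tau^*N$ has label $\tau^*s$.
\end{Cor}
\begin{proof}
We may assume that $N=P$ is simple. Take $\cL,P',Q$ as above. The kernel $\tau^*Q$ is admissible and indecomposable, so it has a single label $s'$. All constituents of $\tau^*Q\circ\tau^*P$ and $\tau^*Q\circ\tau^*P'$ then have label $s'$, in particular $\tau^*P$ and $\tau^*P'$. But $\tau^*P'$ is a constituent of $\cN_{\tau^*\cL}$, so $s'=\tau^*s$.
\end{proof}

\subsection{Specialization}\label{SS:spec}
Let $V\subset\kb$ be a valuation ring over a place $v$ of $k$, with residue field $\overline F$. Fix $\tau\in\Gal(\kb/k)$ which preserves $V$ and induces the Frobenius of $F$. For a separated scheme of finite presentation over $V$, restriction to the generic fiber is an equivalence between universally locally acyclic (ULA) complexes and constructible complexes over $\kb$ (see \cite{HS}). Let $\Psi(\cF)$ be the special fiber of the ULA extension of $\cF$. An isomorphism $\tau^*\cF\simeq\cF$ makes $\Psi(\cF)$ a Weil complex.

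If the composition of the ULA extensions of two kernels is ULA, then $\Psi(\cF\circ\cG)=\Psi(\cF)\circ\Psi(\cG)$. This condition is inherited by direct summands of $\cF$ and $\cG$.

\begin{Lem}\label{L:ula}
Let $f:\bY'\to\bY$ and $g:\bY'\to\GG_m^r$ be morphisms of separated schemes of finite type over a ring of $S$-integers of $k$, and let $\cF$ be a constructible complex on $\bY'$. For all but finitely many $v$, the complex $f_!(\cF\ten g^*\cL)$ is ULA over $V$ for every Kummer sheaf $\cL$ of order prime to $p$.
\end{Lem}
\begin{proof}
Stratify $\bY'$, resolve singularities over $k$ and enlarge $S$. This reduces us to the case where $\cF$ is lisse and $\bY'$ is the complement of a relative normal crossing divisor in a smooth scheme which is proper over $\bY$. None of these choices involves $\cL$. Since $k$ has characteristic zero, $\cF\ten g^*\cL$ is tame along the divisor, and by Abhyankar's lemma its extension by zero is ULA. Proper direct image preserves this property.
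\end{proof}

\subsection{Proof of Theorem \ref{T:series}}\label{SS:proofseries}
We discard finitely many places so that Lemma \ref{L:ula} applies to $\cK_\cL$, $E_\cL$, $\cN_{\cL'}$, $E_\cL\circ E_{\cL'}$ and $E_\cL\circ\cN_{\cL'}$. We also require $p$ to be prime to the torsion of $X^*(\bT)/\Lambda$. Then by \eqref{E:image} all labels which occur have order prime to $p$.

Let $R_{\theta,w}$ be a Deligne--Lusztig character of $G$ and let $\cL=\cL_\theta$. The sheaf $\tau^*\cL$ is $W$-conjugate to $\cL$ by means of $w$. This gives an isomorphism $\tau^*\cK_\cL\simeq\cK_\cL$, the unique extension of the evident one over the regular semisimple locus. By Lusztig's theorem (\cite{Lu1}, recalled in \cite[\S3]{BK2}), $\chi(\Psi\cK_\cL)$ is a non-zero multiple of $R_{\theta,w}$. So $\chi(\Psi E_\cL)$ is a non-zero multiple of the operator $\sum_gR_{\theta,w}(g)g$ on $\cS(X)$. By Corollary \ref{C:galois} Frobenius permutes the summands $\Psi(E_\cL)_s$ as it permutes the labels. Hence
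$$
\chi(\Psi E_\cL)=\sum_{s\in\Par_F}e_{\theta,w,s},\qquad\text{where } e_{\theta,w,s}=\chi(\Psi(E_\cL)_s).
$$
The matrices $e_{\theta,w,s}$ commute with $G$, since the perverse cohomology sheaves of a direct summand of $\Psi E_\cL$ are $\bG$-equivariant.

If $N$ has label $s'$ then so does $E_\cL\circ N$, whereas its summand $(E_\cL)_s\circ N$ has label $s$. Therefore
\begin{equation}\label{E:orth}
(E_\cL)_s\circ N=0\quad\text{for }s\ne s'.
\end{equation}
Taking $N=(E_{\cL'})_{s'}$ we get $e_{\theta,w,s}\,e_{\theta',w',s'}=0$ for $s\ne s'$.

The character of the regular representation of $G$ is a linear combination of the $R_{\theta,w}$ (cf. \cite[7.5]{DL}). So there are constants $c_{\theta,w}$ such that the operators $e_s=\sum_{\theta,w}c_{\theta,w}e_{\theta,w,s}$ add up to the identity. Being mutually orthogonal, they are idempotents. We define $\cS(X)_s$ to be the image of $e_s$. Equivalently, it is the sum of the images of all the $e_{\theta,w,s}$.

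We have $e_{\theta,w,s}=\chi(\Psi E_\cL)e_s$, and the image of $\sum R_{\theta,w}(g)g$ lies in the series of $\theta^{-1}$. Together with \eqref{E:image} this proves (1). Assertion (2) follows from \eqref{E:orth} with $N=\cN_{\cL_\theta}$. \qed

\section{The basic bimodule}\label{S:K}

We return to the field $\CC$ and fix a good $\rho$.

\subsection{Products of $\Gamma$-functions}
Let $\xi_0\in\Lambda\ten\QQ$ be a fixed point of the action $w\cdot\xi$. By \eqref{E:assume} the class of $\la\lambda,\xi_0\ra$ modulo $\ZZ$ depends only on the $W_X$-orbit of the cocharacter $\lambda$. Hence $W_X$ permutes the affine functions
$$
l_i(\xi)=\la\lambda_i,\xi\ra-\lfloor\la\lambda_i,\xi_0\ra\rfloor .
$$
Let $g(z)=(1-e^{2\pi iz})\Gamma(z)$ be Hankel's contour integral of $e^{-t}t^z\,dt/t$. It is entire, it satisfies $g(z+1)=zg(z)$, and its zeros are the positive integers, all of them simple. For $m\in\ZZ$ put
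$$
g_m(\xi)=\prod_{i=1}^ng\big(l_i(\xi+m\sigma)\big).
$$
The invertible function $f^\sigma$ is a $\bG$-eigenfunction, so $\sigma$ is $W$-invariant and $g_m$ is a holomorphic function on $\fc$. In $\hD$ we have
\begin{equation}\label{E:shift}
g_{m+1}\in Zg_m,\qquad g_{m+1}=f^{-\sigma}g_mf^\sigma .
\end{equation}

\begin{Lem}\label{L:key}
For every $\Sigma$ there is $c\ge0$ such that for all $m$ the functions $g_m(x)/g_{m-c}(y)$ and $g_m(y)/g_{m-c}(x)$ are regular on $\Gamma_\Sigma$.
\end{Lem}
\begin{proof}
The variety $\Gamma_\Sigma$ is symmetric and is preserved by translation by $\sigma$. So it suffices to treat the first function with $m=0$. Choose an integer $C\ge1$ with $|\la\lambda_i,\epsilon\ra|\le C$ for all $i$ and all $\epsilon\in\Sigma$, and put $c=2nC$. Our function is rational. By faithful flatness it is enough to show that it is holomorphic near each point $(x_1,y_1)$ of $\Gamma_\Sigma$.

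Lift $x_1,y_1$ to $\xi_1,\eta_1\in\fa^*$. Among the $n+1$ numbers $0,2C,\dots,2nC$ there is a number $t$ such that no $l_i(\xi_1)$ is an integer in the interval $(t-C,t+C]$. Put
$$
P(\xi)=\prod_{l_i(\xi_1)\in\ZZ_{>t}}\big(l_i(\xi)-l_i(\xi_1)\big),\qquad
P'(\eta)=\prod_{l_i(\eta_1)\in\ZZ_{>t}}\big(l_i(\eta)-l_i(\eta_1)\big).
$$
These are invariant under the stabilizers of $\xi_1$ and $\eta_1$, so they are holomorphic germs on $\fc$ at $x_1$ and $y_1$. Since $t\ge0$, the germ $P$ divides $g_0$. Since $t\le c\le c\la\lambda_i,\sigma\ra$, the germ of $g_{-c}$ divides $P'$. It remains to check that $P(x)=P'(y)$ on $\Gamma_\Sigma$ near $(x_1,y_1)$.

A nearby point lifts to a pair $(\xi,\eta)$ close to $(\xi_1,\eta_1)$ with $\xi=w\cdot\eta+\epsilon$, where $w\in W_X$ and $\epsilon\in\Sigma$ also satisfy $\xi_1=w\cdot\eta_1+\epsilon$. So there are a permutation $\pi$ and integers $e_i\in[-C,C]$ such that $l_i(\xi)=l_{\pi(i)}(\eta)+e_i$, and the same holds for $(\xi_1,\eta_1)$. By the choice of $t$ we have $l_i(\xi_1)\in\ZZ_{>t}$ if and only if $l_{\pi(i)}(\eta_1)\in\ZZ_{>t}$. Thus $\pi$ matches the factors of $P(\xi)$ with those of $P'(\eta)$.
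\end{proof}

By \eqref{E:commute}, for every $d\in D$ there is $c$ such that
\begin{equation}\label{E:ore}
g_md\in Dg_{m-c}\quad\text{and}\quad dg_m\in g_{m-c}D\quad\text{for all }m.
\end{equation}
Hence we get a $\bG$-equivariant sub-bimodule of $\hD$
$$
K_\rho=\bigcup_mDg_m=\bigcup_mg_mD .
$$

Let $\bO$ have maximal rank. By Lemma \ref{L:orbit} we have $l_i\circ\phi=\lambda_i'+c_i$, where $\lambda_i'$ is a cocharacter of $\bA_\bO$ and $c_i\in\QQ$. Put $K_\bO=\bigcup_mD_\bO\,(g_m\circ\phi)$. This bimodule is a direct image:
\begin{equation}\label{E:euler}
K_\bO\simeq r_+\Big(e^{-\sum t_i}\prod t_i^{c_i}\Big),\qquad r(t,x)=\Big(x,\prod\lambda_i'(t_i)\,x\Big).
\end{equation}
Indeed, Hankel's integral identifies the Mellin transform of $\CC[t^{\pm1}]e^{-t}$ with the flat $\CC[z]$-module $\bigcup_m\CC[z]g(z+m)$. This gives \eqref{E:euler} for $n=1$, and the general case follows by composition (cf. \cite{LS}).

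\begin{Thm}\label{T:K}
\begin{enumerate}
\item The bimodule $K_\rho$ is simple.
\item The functor $K_\rho\ten_D-$ is exact. If $\rho_1,\rho_2$ are good for the same $\sigma$, then $K_{\rho_1}\ten_DK_{\rho_2}=K_{\rho_1\oplus\rho_2}$.
\item For a $Z$-finite complex $N$ the map $\eta_\rho:K_\rho\ten_DN\to\hD\ten_DN\simeq N$ is a quasi-isomorphism.
\item If $\bO$ has maximal rank, then $K_\rho\ten_DN_\bO$ and $N_\bO\ten_{D_\bO}K_\bO$ are the same sub-bimodule of $\widehat N_\bO$.
\end{enumerate}
\end{Thm}
\begin{proof}
Let $K'\subset K_\rho$ be a non-zero sub-bimodule, and let $J$ be the set of $d\in D$ such that $dg_m\in K'$ for some $m$. By \eqref{E:shift} the same then holds for all larger $m$. So $J$ is a non-zero left ideal. It is also a right ideal, since $dd'g_{m+c}\in dg_mD$ by \eqref{E:ore}. As $D$ is simple, some $g_m$ lies in $K'$. Conjugating by powers of $f^\sigma$ we get all of them, which proves (1).

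The element $g_m$ is not a zero divisor in $\hZ$. A finitely generated torsion-free $Z$-module embeds into a free one, so $g_m$ is injective on $\hZ\ten_ZM$ for every torsion-free $M$. In particular, $g_mD$ is a free right $D$-module, and $K_\rho$ is flat. Moreover, $K_\rho\ten_DN$ is the direct limit of the spaces $g_m\ten N$ as $m\to-\infty$. Taking $N=K_{\rho_2}$ we get (2).

By exactness it suffices to prove (3) for a module $N$. There it follows from the fact that at a given point of $\fc$ the function $g_m$ does not vanish for $m\ll0$.

In (4) the bimodule $N_\bO$ is bounded and torsion-free as a right $Z$-module, hence also as a left one. So the two tensor products embed into $\widehat N_\bO$, with images $\bigcup g_mN_\bO$ and $\bigcup N_\bO g_m$. These coincide by Lemma \ref{L:key} and \eqref{E:commute}.
\end{proof}

\section{$\gamma$-sheaves on split tori}\label{S:torus}

The bimodule $K_\rho$ has irregular singularities. We first explain how to trade them for an additional variable, and then compute the case of a torus.

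\subsection{Exponential kernels}
Let $\cE(\bY)$ be the quotient of the derived category of $\bY\x\Aone$ by the complexes pulled back from $\bY$ (cf. \cite{KoS}). Kernels in $\cE$ are composed using additive convolution along $\Aone$. Let $z$ be the coordinate on $\Aone$. Over $\overline F$ we have the functor
$$
\Exp_\psi(\cP)=\mathrm{pr}_!(\cP\ten\cL_\psi(z)),
$$
which respects composition. Over $\kb$ let $\Fou(\cP)$ be the Fourier transform of the corresponding $D$-module with kernel $e^{-uz}$, restricted to $u\ne0$. This functor is exact, and it takes a simple object which is not a pull-back to a simple one. It is fully faithful on $\cE(\bY)$, because inverting $u$ amounts to convolution with a regular holonomic module.

The cocharacter $\nu=\sum\lambda_i$ is $W_X$-invariant, so it vanishes on the spherical roots. Hence giving $V_\mu$ the degree $\la\nu,\mu\ra$ defines a grading of $\CC[\bX]$. We get an action of $\GG_m$ on $\bX$, written $x\mapsto\nu(t)x$, which commutes with $\bG$ and for which $\ba$ is equivariant. Its Euler field is the element $\la\nu,\cdot\ra$ of $Z$. Put
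$$
h(x,y,u)=(\nu(u)^{-1}x,y).
$$
A {\it model} of $K_\rho$ is an object $\cP_\rho\in\cE(\bX\x\bX)$, defined over $k$, together with an isomorphism $\Fou(\cP_\rho)\simeq h^*K_\rho$.

The argument which gave \eqref{E:euler} provides models in two cases. If $\bX=\bA$, we take the $!$-direct image $\cP_{\bA,\rho}$ of $\qlb[n]$ under $(t,x)\mapsto(x,p_\rho(t)x,\sum t_i)$. Thus $\bPhi_{\bA,\rho,\psi}=\Exp_\psi(\cP_{\bA,\rho})(\frac n2)$. If $\bX$ is arbitrary and $\rho$ is replaced by the single weight $\nu$, we take the $!$-direct image $\cP_\nu$ of $\qlb[1]$ under $(t,x)\mapsto(x,\nu(t)x,t)$.

\subsection{Comparison with the determinant}\label{SS:c}
Suppose that a model $\cP_\rho$ is given. If a kernel $N$ is $Z$-finite, then by Theorem \ref{T:K}(3) both $\Fou(\cP_\rho\circ N)$ and $\Fou(\cP_\nu\circ N)$ are identified with $h^*N$. We obtain an isomorphism in $\cE$
$$
\beta_N:\cP_\rho\circ N\to\cP_\nu\circ N .
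$$
It is natural in $N$ and compatible with composition on the right. It is transcendental, however, and need not commute with the element $\tau$ of \S\ref{SS:spec}. If $\tau^*N$ is $Z$-finite as well, we define an automorphism $c(N)$ of $\cP_\nu\circ N$ by
\begin{equation}\label{E:c}
\beta_{\tau^*N}=\tau^*\big(c(N)\beta_N\big).
\end{equation}
Like $h^*$, the functor $N\mapsto\cP_\nu\circ N$ is exact and is fully faithful on perverse kernels. So for perverse $N$ we may regard $c(N)$ as a natural automorphism of $N$.

\begin{Prop}\label{P:torus}
Let $\bX=\bA$ and let $\cL$ be a Kummer sheaf on $\bA$. Put $\cL_i=\lambda_i^*\cL$.
\begin{enumerate}
\item The scalar $c(\cL)$ depends only on the unordered collection $\cL_1,\dots,\cL_n$.
\item For almost all $F$, if this collection is $\tau$-stable and of order prime to $p$, then
$$
c(\cL)\cdot q^{1/2}\gamma_\psi(\nu^*\cL)=q^{n/2}\gamma_\psi(\cL_1,\dots,\cL_n).
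$$
\end{enumerate}
\end{Prop}
\begin{proof}
Let $\cJ(\cL_1,\dots,\cL_n)$ be the $!$-direct image of $\cL_1\boxtimes\dots\boxtimes\cL_n[n]$ under the sum map $\GG_m^n\to\Aone$. Then $\cP_{\bA,\rho}\circ\cL=\cL\boxtimes\cJ(\cL_1,\dots,\cL_n)$, and $\beta_\cL$ comes from an isomorphism
$$
b:\cJ(\cL_1,\dots,\cL_n)\to\cJ(\cL_1\ten\dots\ten\cL_n)\quad\text{in }\cE(\mathrm{pt}).
$$
Both Fourier transforms have rank one, so $b$ is determined by its fiber at $u=1$. There the first object is the top de Rham cohomology of $\prod e^{-t_i}t_i^{\xi_i}$, where $\xi_i$ is an exponent of $\cL_i$, and $\eta_\rho$ is integration over the product of $n$ Hankel contours. The same description with one variable applies to $\eta_\nu$. Hence $b$ depends only on $\cL_1,\dots,\cL_n$.

A permutation $\pi$ of the coordinates multiplies the orientation of the contour by $\operatorname{sign}(\pi)$. So the isomorphisms $b$ are compatible with the maps $\operatorname{sign}(\pi)\pi$. These maps are defined over $k$, which proves (1).

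In (2) let $\pi$ be a permutation which takes $(\tau^*\cL_i)$ to $(\cL_i)$ and whose cycles are the Frobenius orbits. Let $r$ be the number of cycles. Equip $\cJ(\cL_1,\dots,\cL_n)$ with the Weil structure $\operatorname{sign}(\pi)\pi$. By \eqref{E:c}, $b$ takes it to $c(\cL)$ times the standard Weil structure on $\cJ(\nu^*\cL)$. Now apply $\Exp_\psi\Psi$ and use Lemma \ref{L:ula}. By the trace formula, the eigenvalue of Frobenius on the source is $(-1)^{n-r}(-1)^n$ times the product of the $r$ Gauss sums in \eqref{E:gamma}. This is $q^{n/2}\gamma_\psi(\cL_1,\dots,\cL_n)$. On the target the standard Weil structure gives $q^{1/2}\gamma_\psi(\nu^*\cL)$.
\end{proof}

\section{$\gamma$-sheaves: the main results}

\begin{Prop}\label{P:model}
After a finite extension of $k$, the bimodule $K_\rho$ has a model $\cP_\rho$ which is, up to shift, a simple perverse sheaf of geometric origin on $\bX\x\bX\x\Aone$. It can be chosen so that the isomorphism
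\begin{equation}\label{E:horo}
\cP_\rho\circ\cH\simeq\cH\circ\cP_{\bA,\rho}\quad\text{in }\cE(\bX\x\bA)
\end{equation}
given by Theorem \ref{T:K}(4) for $\bO=\bX^\circ$ is defined over $k$. In particular, $K_\rho$ is holonomic.
\end{Prop}
\begin{proof}
Let $\cR_\bO$ be the constant sheaf on $\bO\x_{\bA_\bO}\bO$, extended by zero to $\bX\x\bX$. The map $\bU\x\bO\to\bO\x_{\bA_\bO}\bO$ is a fibration in affine spaces. So $E(\qlb|_\bU)$ is glued from the $\cR_\bO$, and $E(\Spr)$ is glued from kernels $\Av_\bC(\cR_\bO)$. The simple bimodule $D$ is a direct summand of $E(\Spr)$. Hence it is a constituent of some $\Av_\bC(\cR_\bO)$.

Note that $\cR_\bO$ has the form $N_\bO\ten_{D_\bO}M$. Since $D$ is not $Z$-torsion, Lemma \ref{L:orbit} shows that this $\bO$ has maximal rank. The functor $K_\rho\ten_D-$ is exact, and it commutes with $\Av_\bC$ because $K_\rho$ is equivariant. Therefore $K_\rho$ is a subquotient of the cohomology of
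\begin{equation}\label{E:geom}
\Av_\bC(K_\rho\ten_D\cR_\bO)=\Av_\bC(N_\bO\ten_{D_\bO}K_\bO\ten_{D_\bO}M).
\end{equation}

The group $\GG_m$ preserves $\bO$ and acts on $\bA_\bO$ through a cocharacter $\nu'$. Its Euler field acts on $j_+(\mathcal O_\bO f^\xi)$ with eigenvalues in $\la\nu',\xi\ra+\ZZ$, and one of these is $\la\nu,\phi(\xi)\ra$. Thus in \eqref{E:euler} we have $\sum\lambda_i'=\nu'$ and $\sum c_i\in\ZZ$. The substitution $t_i\mapsto ut_i$ now shows that applying $h^*$ to \eqref{E:geom} just replaces $e^{-\sum t_i}$ by $e^{-u\sum t_i}$.

So the result is $\Fou(\cG)$, where $\cG$ is obtained from the Kummer sheaf $\prod t_i^{c_i}$ by inverse and direct images, the map to $\Aone$ being $\sum t_i$. By Theorem \ref{T:K}(1) the module $h^*K_\rho$ is simple. Hence it is $\Fou(\cP_\rho)$ for a constituent $\cP_\rho$ of $\cG$. This constituent is defined over a finite extension of $k$.

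The map $\ba$ is a fibration in affine spaces, so $\cH\circ-$ is fully faithful. Also $\Fou(\cP_{\bA,\rho})$ is simple, by Theorem \ref{T:K}(1) for the torus. Hence the morphisms between the two sides of \eqref{E:horo} form a line. Twisting $\cP_\rho$ by a character, we make the Galois action on this line trivial.
\end{proof}

\subsection{The kernel $\bPhi_{\bX,\rho,\psi}$}
Spread $\cP_\rho$ out over a ring of $S$-integers and define
$$
\bPhi_{\bX,\rho,\psi}=\Exp_\psi(\Psi\cP_\rho)(\tfrac n2).
$$
Like $K_\rho$, it is $\bG$-equivariant. The isomorphism \eqref{E:horo} spreads out too, and this gives Theorem \ref{T:main}(3). By Theorem \ref{T:K}(2) and the full faithfulness of $\Fou$ we have $\cP_{\rho_1}\circ\cP_{\rho_2}\simeq\cP_{\rho_1\oplus\rho_2}$ in $\cE$. Here we use that $K_{\rho_1}$ is equivariant for the $\GG_m$-action attached to $\rho_2$, whose Euler field lies in $Z$. This gives \eqref{E:mult}.

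For almost all $F$ the sheaf $\Psi\cP_\rho$ is simple and is not a pull-back from $\bX\x\bX$ (cf. \cite[\S6.1]{BBD}). It is equivariant for the action $(x,y,z)\mapsto(\nu(t)x,y,t^{-1}z)$, since $h$ is invariant under $(x,y,u)\mapsto(\nu(t)x,y,tu)$. Thus its Fourier--Deligne transform along $\Aone$ is simple, $\GG_m$-equivariant and not supported at $u=0$. The slice $u=1$ is the quotient of the locus $u\ne0$ by $\GG_m$. So the restriction to this slice is simple, which is Theorem \ref{T:main}(1).

\begin{Prop}\label{P:scalar}
Let $P$ be a character sheaf with label $s$. Then $c(P)=c(\cL)$ for every $\cL\in s$, where $c(\cL)$ is the scalar of Proposition \ref{P:torus}.
\end{Prop}
\begin{proof}
By Proposition \ref{P:torus}(1) it is enough to treat one $\cL\in s$. Take $\cL,P',Q$ from Proposition \ref{P:link}. Since $Q$ is indecomposable, $c(Q)$ has a single eigenvalue. The automorphisms $c(Q\circ P)$ and $c(Q\circ P')$ are induced by $c(Q)$. By naturality, both $c(P)$ and $c(P')$ are equal to this eigenvalue.

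The kernel $\cN_\cL$ is $\cH\circ\cL$ in the first variable. The equality of Theorem \ref{T:K}(4) takes place inside $\widehat N_\bO$. Hence it intertwines the maps $\eta_\rho$ for $\bX$ and for $\bA$, and the same holds for $\eta_\nu$. So \eqref{E:horo} and its evident analogue for $\nu$ carry $\beta_{\cN_\cL}$ to $\cH\circ\beta_\cL$, up to a constant independent of $\cL$. Both of these isomorphisms are defined over $k$. Therefore $c(\cN_\cL)=c(\cL)$, and so $c(P')=c(\cL)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}(2)}
Discard finitely many further places so that Lemma \ref{L:ula} applies to $\cP_\rho\circ E_{\cL'}$ and $\cP_\nu\circ E_{\cL'}$ for all Kummer sheaves $\cL'$ on $\bT$ of order prime to $p$. Let $s\in\Par_F$ and $\cL\in s$. By \S\ref{SS:proofseries}, the space $\cS(X)_s$ is spanned by the columns of the matrices $\chi(\Psi N)$, where $N=(E_{\cL'})_s$ is equipped with an isomorphism $\tau^*N\simeq N$.

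By \eqref{E:c}, the isomorphism $\beta_N$ takes the Weil structure on $\cP_\rho\circ N$ to the one on $\cP_\nu\circ N$ composed with $c(N)$. The socle filtration on each perverse cohomology sheaf of $N$ is $\tau$-stable. By Proposition \ref{P:scalar}, $c(N)$ acts on its graded pieces as the scalar $c(\cL)$. Applying $\Exp_\psi\Psi$ and taking traces, we get
$$
q^{n/2}\big(\chi(\bPhi_{\bX,\rho,\psi})\chi(\Psi N)\big)(x,y)
=-c(\cL)\sum_{t\in F^\x}\psi(t)\,\chi(\Psi N)(\nu(t)x,y).
$$

On a simple bimodule with label $s$ the Euler field acts semisimply, since its nilpotent part is an endomorphism. Its eigenvalues are exponents of $\nu^*\cL$. Hence every constituent of $N$ is $\GG_m$-equivariant against $\nu^*\cL$ in the first variable, and $\chi(\Psi N)$ transforms under $F^\x$ by the corresponding character. So the right hand side equals
$$
c(\cL)\,q^{1/2}\gamma_\psi(\nu^*\cL)\,\chi(\Psi N)(x,y).
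$$
By Proposition \ref{P:torus}(2) this is $q^{n/2}\gamma_{\rho,\psi}(s)\,\chi(\Psi N)(x,y)$, as required. \qed

\end{document}
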